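\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\bH}{\overline H}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}

\title{One force, one solution for randomly forced Hamilton--Jacobi equations on the line}
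\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hamilton--Jacobi equations on the real line with a spatially homogeneous random force are studied, with and without viscosity. For every average slope there is almost surely a unique global solution, and it attracts all initial data of that slope. This proves the one force, one solution conjecture of Bakhtin and Khanin in dimension one for a class containing all uniformly convex Hamiltonians of polynomial growth. An algebraic rate of convergence, uniform in the viscosity, is also obtained.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the long-time behaviour of the equation
\begin{equation}\label{eq:HJ}
\mathrm dh=\big(\nu\,\partial_x^2h+H(\partial_xh)\big)\dd t+\mathrm dW,\qquad x\in\R,
\end{equation}
where $\nu\ge0$, $H$ is convex, and the force is regular and stationary in space and either white in time or a sequence of independent kicks. The derivative $u=\partial_xh$ solves the conservative SPDE
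\begin{equation}\label{eq:CL}
\mathrm du=\big(\nu\,\partial_x^2u+\partial_xH(u)\big)\dd t+\partial_x\,\mathrm dW ,
\end{equation}
which is the stochastic Burgers equation when $H$ is quadratic.

The average slope $b=\lim_{|x|\to\infty}h(t,x)/x$ is conserved. Bakhtin and Khanin \cite{BK18} conjectured that nothing else is remembered: for a general convex Hamiltonian, every $\nu\geq0$ and every $b$, there should almost surely be exactly one solution of slope $b$ defined for all $t\in\R$, up to an additive constant. This is the \emph{one force, one solution} principle, and it is the starting point of their approach to KPZ universality. For homogeneous forcing on the line it has, to our knowledge, been proved only for quadratic $H$. In that case Galilean invariance relates all slopes to one another, and the Cole--Hopf transform linearises the viscous equation. For other Hamiltonians, even the existence of an ergodic stationary solution with prescribed slope was left open in \cite{DDGLR23}. An informal version of our first main result reads as follows.

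\begin{theorem}[see Theorem~\ref{thm:main}]
Under Assumptions~\ref{ass:H} and~\ref{ass:W}, for every $b\in\R$, equation \eqref{eq:HJ} almost surely has a global solution of slope $b$, unique up to an additive constant. Modulo constants, it attracts every continuous initial datum of slope $b$ in the pullback sense.
\end{theorem}

No nondegeneracy of the noise and no decay of its spatial correlations is required.

\begin{example}\label{ex}
The assumptions hold for every $\nu\ge0$ if $H$ is uniformly convex with polynomial growth, or if $H(p)=|p|^q$ with $q\ge2$. For $\nu=0$ they also hold for $H(p)=|p|^q$ with $1<q<2$.
\end{example}

Our strategy comes from the work of Fehrman, Gess and Gvalani \cite{FGG22} on conservative SPDEs on the torus. They drive two solutions by the same noise and base the whole ergodic theory on the pathwise $L^1$-contraction. For \eqref{eq:CL} this is the estimate
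\begin{equation}\label{eq:L1}
\int_\R\big(u_1(t)-u_2(t)\big)_+\dd x\le\int_\R\big(u_1(s)-u_2(s)\big)_+\dd x,\qquad s\le t .
\end{equation}
On the line, \eqref{eq:L1} implies that the solutions started from constants $b$ and $b+\delta$ remain ordered, and so remain at mean distance exactly $\delta$. A change of slope therefore costs only $\delta$, uniformly in time. To synchronise two solutions of equal slope, it suffices to order two solutions of slightly different slopes.

In \cite{FGG22} solutions are brought together by waiting until they follow the deterministic dynamics. On the line the noise is never small everywhere, and we replace this step by two facts. First, the effective Hamiltonian inherits the strict convexity of $H$ (Proposition~\ref{prop:convex}). Second, although \eqref{eq:HJ} cannot be linearised, its exponential transform is subadditive up to a small error (Proposition~\ref{prop:max}). Together they show that solutions of different slopes depend on disjoint parts of their initial data, up to a rapidly decaying error. The data can then be altered so that \eqref{eq:L1} applies. The argument is quantitative, which gives the second main result.

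\begin{theorem}[see Theorem~\ref{thm:rate} and Corollaries~\ref{cor:inv} and~\ref{cor:nu}]
Let $H$ be uniformly convex with polynomial growth. The solution of \eqref{eq:CL} started from the constant $b$ approaches the stationary solution in mean at rate $T^{-1/4+\gamma}$, for every $\gamma>0$ and uniformly in $\nu\in[0,1]$. There is exactly one invariant measure of slope $b$, it is strongly mixing, and the stationary solutions converge as $\nu\to0$.
\end{theorem}

We know of no earlier rate for homogeneous smooth forcing on the line, even for the Burgers equation. For short-range noise, KPZ scaling predicts the rate $T^{-1/3}$, which we do not reach. The conjecture of \cite{BK18} is made in every dimension. We do not treat dimensions $d\ge2$, or subquadratic Hamiltonians when $\nu>0$.

\subsection{Overview of the literature}

In compact domains the one force, one solution principle goes back to Sinai \cite{Sin91} and to E, Khanin, Mazel and Sinai \cite{EKMS00}. Higher dimensions and more general nonlinearities are treated in \cite{IK03,DS05,DV15}.

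For the Burgers equation on the line, the principle was proved in the inviscid case for Poissonian forcing in \cite{BCK14} and for kicks in \cite{Bak16}. The viscous equation with kicks and its inviscid limit are treated in \cite{BL19,BL18}. Dunlap, Graham and Ryzhik \cite{DGR21} used the $L^1$-contraction to prove existence, uniqueness and stability of spatially homogeneous invariant measures for the viscous Burgers equation with white-in-time forcing. The KPZ equation with space-time white noise is treated in \cite{JRS22}.

The closest work for non-quadratic $H$ is that of Drivas, Dunlap, Graham, La and Ryzhik \cite{DDGLR23}. For viscous equations with kicks, they obtain a unique ergodic homogeneous invariant measure for each mean in a non-explicit unbounded set. They allow a solution-dependent diffusivity and subquadratic Hamiltonians, so neither class of equations contains the other. Polynomial mixing for a viscous conservation law on the line is also the subject of \cite{GL26}; as far as we know, that line of work concerns noise which decays at infinity.

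Several of our tools have precedents. Shearing a white-in-time environment is the device by which Bakhtin and Dow \cite{BD23} proved differentiability of effective Lagrangians, and Proposition~\ref{prop:convex} is a quantitative dual form of their argument. Almost additivity is deduced from concentration as in \cite{GZ23}. The combination of curvature with a square-root fluctuation bound is due to Newman and Piza \cite{NP95}. Trapping a solution between stationary solutions of nearby slopes is standard in the theory of Busemann functions; see \cite{GRS17,JRS22}.

\section{Pathwise stability for forced Hamilton--Jacobi equations}

This section introduces the assumptions and the solution operators. The pathwise contraction is stated in Theorem~\ref{thm:flow}, and the substitute for the Cole--Hopf transform in Proposition~\ref{prop:max}. We write $\jb x=1+|x|$, and $q'$ for the exponent conjugate to $q$.

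\begin{assumption}\label{ass:H}
The function $H\colon\R\to\R$ is convex and superlinear, with $H(0)=0$. Let $L(v)=\sup_p(pv-H(p))\geq0$. There are $K\ge1$, $q>1$ and $m\ge2$ such that:
\begin{enumerate}
\item $H(p)\le K(1+|p|^q)$ for all $p$.
\item $L(v+\eps)+L(v-\eps)-2L(v)\le K\eps^{m'}(1+L(v))$ for all $v$ and all $\eps\in[0,1]$.
\item $\nu\in[0,K]$, and if $\nu>0$ then $H(p+r)+H(p-r)-2H(p)\ge r^2/K$ for all $p$ and all $r\ge1$.
\end{enumerate}
\end{assumption}

\begin{remark}
The normalisation $H(0)=0$ only adds a multiple of $t$ to $h$. If $H''\ge1/K$, then $L''\le K$ and one may take $m=2$. For $H(p)=|p|^q$ one may take $m=\max(q,2)$. This verifies Example~\ref{ex}.
\end{remark}

\begin{assumption}\label{ass:W}
We have $W(0,\cdot)=0$, and one of the following holds.
\begin{enumerate}
\item \emph{White noise:} $W$ is a two-sided Wiener process whose spatial covariance is $Q(x-y)$ for a smooth positive definite function $Q$.
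\item \emph{Kicks:} $W(t)-W(s)=\sum_{k\in\Z\cap(s,t]}F_k$, where the $F_k$ are i.i.d.\ stationary processes on $\R$ and $\|F_0\|_{C^4([0,1])}$ has moments of all orders.
\end{enumerate}
\end{assumption}

For $\gamma>0$ and $T\ge1$ set
\[
Z_{\gamma,T}=1+\sup\big\{\jb x^{-\gamma}|\partial_x^j(W(t,x)-W(s,x))|\colon x\in\R,\ j\le4,\ s,t\in[-T,T],\ |t-s|\le1\big\}.
\]
Summing high moments over unit squares shows that $\|Z_{\gamma,T}\|_{L^r(\P)}=O(T^{\gamma'})$ for all $r<\infty$ and $\gamma,\gamma'>0$. We discard the null set on which some $Z_{\gamma,T}$ is infinite.

Constants $C$ may depend on $H$, $K$, $q$, $m$, the law of $W$, auxiliary exponents such as $\gamma$ and $r$, and a bound for the slopes under consideration. They never depend on $\nu$.

Let $\cX$ be the space of continuous functions with $\|\phi\|=\sup_x|\phi(x)|/\jb x<\infty$. The functions \emph{of slope $b$} form the closed subset
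\[
\cX_b=\{\phi\in\cX\colon\phi(x)/x\to b\text{ as }|x|\to\infty\}.
\]
We say that $\phi_n\to\phi$ \emph{boundedly} if the convergence is locally uniform and $\sup_n\|\phi_n\|<\infty$.

Solutions are defined by the usual control formula, which for $\nu=0$ is the Lax--Oleinik formula. Let $B$ be a Brownian motion on an auxiliary probability space with expectation $\bE$. A \emph{control} is a bounded progressively measurable process $\alpha$ on this space. Given $s\le t$ and $x\in\R$, put
\[
X_r=x+\int_0^r\alpha_\sigma\dd\sigma+\sqrt{2\nu}\,B_r,\qquad X^*=\sup_{r\le t-s}|X_r|,\qquad\cL=\bE\int_0^{t-s}L(\alpha_r)\dd r,
\]
and
\[
I[W]=W(t,x)-\bE\,W(s,X_{t-s})+\bE\int_0^{t-s}(\alpha_r\partial_xW+\nu\,\partial_x^2W)(t-r,X_r)\dd r .
\]
By It\^o's formula, $I[W]$ does not change when a function of $x$ alone is added to $W$. If $W$ is absolutely continuous in time, then
\begin{equation}\label{eq:Ismooth}
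I[W]=\bE\int_0^{t-s}\partial_tW(t-r,X_r)\dd r .
\end{equation}
For kicks, $I[W]=\sum_{s<k\le t}\bE F_k(X_{t-k})$.

\begin{definition}\label{def:sol}
The solution of \eqref{eq:HJ} with datum $\phi\in\cX$ at time $s$ is
\[
S_{s,t}\phi(x)=\sup_\alpha\big\{\bE\,\phi(X_{t-s})-\cL+I[W]\big\}.
\]
A \emph{global solution of slope $b$} is a map $h\colon\R\to\cX_b$ with $S_{s,t}h(s)=h(t)$ for all $s\le t$.
\end{definition}

We call the expression in braces the \emph{payoff}. A control is \emph{competitive} if its payoff is at least that of $\alpha=0$. Only competitive controls matter in the supremum.

\begin{lemma}\label{lem:apriori}
Let $0<\gamma\le\frac1{2q}$, $-T\le s\le t\le T$ and $Z=Z_{\gamma,T}$. Every control satisfies
\begin{equation}\label{eq:Ibound}
|I[\partial_x^jW]|\le\tfrac14\cL+CZ^q(1+t-s)\big(\bE\jb{X^*}\big)^{q\gamma},\qquad j=0,1,2 .
\end{equation}
There is an integer $N=N(q)$ such that every control which is competitive for $\phi$ at $x$ satisfies
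\begin{equation}\label{eq:apriori}
|S_{s,t}\phi(x)|+\cL+\bE\jb{X^*}\le C(\|\phi\|+Z+T)^N\jb x .
\end{equation}
\end{lemma}

\begin{proof}
Condition 1 of Assumption~\ref{ass:H} gives $|v|^{q'}\le C(1+L(v))$ and
\begin{equation}\label{eq:young}
y|v|\le\tfrac14L(v)+Cy^q\qquad\text{for }y\ge1 .
\end{equation}
Split $[s,t]$ into intervals of length at most one, and on each of them subtract from $W$ its value at the left endpoint. Then \eqref{eq:Ibound} follows from \eqref{eq:young} with $y=Z\jb{X^*}^\gamma$ and Jensen's inequality.

Let $M=1+\|\phi\|$. We have $\bE\jb{X^*}\le\jb x+CT+\bE\int|\alpha|$. By \eqref{eq:young} and \eqref{eq:Ibound}, the payoff differs from $-\cL$ by at most
\[
\tfrac12\cL+M\jb x+CM^qT+CZ^qT(\jb x+T+\cL)^{1/2}.
\]
For $\alpha=0$ we have $\cL\le CT$. Comparing the two payoffs and absorbing the square root gives \eqref{eq:apriori}.
\end{proof}

Let $\mathrm{Var}_+(f)\in[0,\infty]$ denote the positive variation of $f$ on $\R$. It equals $\int(f')_+$ when $f$ is locally absolutely continuous.

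\begin{theorem}\label{thm:flow}
The operators $S_{s,t}$ map $\cX$ to $\cX$ and $\cX_b$ to $\cX_b$. They preserve order, commute with the addition of constants, are continuous for bounded convergence, and satisfy $S_{r,t}S_{s,r}=S_{s,t}$. Moreover,
\begin{equation}\label{eq:contraction}
\mathrm{Var}_+(S_{s,t}\phi-S_{s,t}\psi)\le\mathrm{Var}_+(\phi-\psi).
\end{equation}
In particular, if $\psi-\phi$ is nondecreasing, then so is $S_{s,t}\psi-S_{s,t}\phi$.
\end{theorem}

\begin{proof}
The statements on order and constants are immediate from the definition.

\emph{Smooth forcing.} Suppose that $W$ is smooth and compactly supported in $x$, and that the data are Lipschitz. By \eqref{eq:Ismooth}, $S_{s,t}\phi$ is Lipschitz in $x$. The following facts are then classical. The operators satisfy the dynamic programming principle, and $S_{s,t}\phi$ is the viscosity solution of \eqref{eq:HJ}, of class $C^{1,2}$ for $t>s$ if $\nu>0$ \cite{FS06}. Its derivative is the bounded solution of \eqref{eq:CL}, in the entropy sense if $\nu=0$, and such solutions satisfy \eqref{eq:L1} \cite{Kru70}. By \eqref{eq:Ismooth}, the solutions with viscosity $\nu$ and viscosity $0$ differ by $O(\sqrt\nu)$.

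\emph{Approximation.} Let $W^n$ be obtained from $W$ by a smooth cutoff at $|x|\sim n$ and a mollification, which in time averages over $[t,t+1/n]$. Then
\[
\eps_n(t)=\sup_x\max_{j\le3}\jb x^{-1/(2q)}|\partial_x^j(W^n-W)(t,x)|
\]
tends to zero for every $t$, and is bounded on compact time intervals. Let $\phi_n\to\phi$ boundedly, and let $x$ range over a compact set. By \eqref{eq:apriori}, all the suprema may be restricted to controls for which $\bE\int|\alpha|^{q'}$ is bounded by a fixed constant.

Uniformly over these controls, $I[W^n]\to I[W]$ by H\"older's inequality, since $\eps_n\to0$ in $L^q(s,t)$. Also $\bE|\phi_n-\phi|(X_{t-s})\to0$, since $X^*$ is bounded in $L^{q'}$. Hence
\begin{equation}\label{eq:approx}
S_{s,t}[W^n]\phi_n\to S_{s,t}[W]\phi\quad\text{boundedly, uniformly in }\nu\in[0,K].
\end{equation}
The same argument with $W^n=W$ proves continuity. By \eqref{eq:approx}, $S_{s,t}\phi\in\cX$ and the flow property passes to the limit. For \eqref{eq:contraction}, approximate $\phi$ and $\psi$ by making them constant beyond $\pm n$ and mollifying. This does not increase $\mathrm{Var}_+(\phi-\psi)$, and $\mathrm{Var}_+$ is lower semicontinuous.

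\emph{Slopes.} Let $\phi\in\cX_b$ and $\theta\in(0,1)$, so that $|\phi(y)-by|\le\theta|y|+C_\theta$. By \eqref{eq:Ibound}, \eqref{eq:apriori} and \eqref{eq:young}, competitive payoffs are at most $bx+\theta|x|+O(\jb x^{1/2})$. The payoff of $\alpha=0$ is at least $bx-\theta|x|-O(\jb x^{1/2})$. Thus $S_{s,t}\phi\in\cX_b$.
\end{proof}

For quadratic $H$ and $\nu>0$, a suitable exponential of $S_{s,t}$ is additive. The next proposition retains one of the two inequalities.

\begin{prop}\label{prop:max}
Let $C_0=4K^2$. For $\lambda\ge C_0$, $\phi,\psi\in\cX$ and $S=S_{s,t}$,
\begin{equation}\label{eq:softmax}
e^{S(\phi\vee\psi)/\lambda}\le e^{S\phi/\lambda}+e^{C_0(t-s)/\lambda^2}\,e^{S\psi/\lambda}.
\end{equation}
In particular, if $t-s\ge C_0^2$, then
\begin{equation}\label{eq:max}
S(\phi\vee\psi)\le(S\phi\vee S\psi)+C\sqrt{t-s}.
\end{equation}
\end{prop}

\begin{proof}
If $\nu=0$, the payoff of a random control is an average of payoffs of deterministic controls. Hence $S(\phi\vee\psi)=S\phi\vee S\psi$.

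Let $\nu>0$. By \eqref{eq:approx} we may assume that $W$ is smooth and compactly supported in $x$, and that $\phi,\psi$ are Lipschitz. Let $h_1,h_2$ be the solutions with data $\phi,\psi$, let $p_i=\partial_xh_i$ and $\kappa=C_0/\lambda$, and set
\[
G=\lambda\log\big(e^{h_1/\lambda}+e^{(h_2+\kappa(t-s))/\lambda}\big),\qquad\theta=e^{(h_1-G)/\lambda}\in(0,1).
\]
Differentiation gives
\begin{equation}\label{eq:super}
\partial_tG-\nu\,\partial_x^2G-H(\partial_xG)-\partial_tW=(1-\theta)\kappa+J(\theta)-\frac\nu\lambda\,\theta(1-\theta)(p_1-p_2)^2,
\end{equation}
where $J(\theta)=\theta H(p_1)+(1-\theta)H(p_2)-H(\theta p_1+(1-\theta)p_2)$. The function $J$ is concave and vanishes at $0$ and $1$, so $J(\theta)\ge2\theta(1-\theta)J(\frac12)\ge0$.

If $|p_1-p_2|\ge2$, condition 3 of Assumption~\ref{ass:H} gives $J(\frac12)\ge(p_1-p_2)^2/(8K)$, and $J(\theta)$ dominates the last term of \eqref{eq:super}. If $|p_1-p_2|<2$, then $(1-\theta)\kappa$ dominates it. Thus $G$ is a supersolution with bounded gradient, and $G(s)\ge\phi\vee\psi$. By It\^o's formula, $G(t,x)$ bounds the payoff of every control for the datum $\phi\vee\psi$. This is \eqref{eq:softmax}, and the choice $\lambda=\sqrt{t-s}$ gives \eqref{eq:max}.
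\end{proof}

\section{Estimates for affine initial data}

We next study the solutions
\[
h^b_{s,t}=S_{s,t}\ell_b,\qquad\ell_b(x)=bx .
\]
Proposition~\ref{prop:flat} shows that they grow at a deterministic speed $\bH(b)$, and Proposition~\ref{prop:convex} shows that $\bH$ is strictly convex.

The functions $h^b_{s,t}-\ell_b$ are jointly stationary in $x$. For a fixed control, the first two $x$-derivatives of the payoff are $b+I[\partial_xW]$ and $I[\partial_x^2W]$. Lemma~\ref{lem:apriori} therefore gives, for $s,t\in[-3T,3T]$ and in the sense of distributions on $(0,1)$,
\begin{equation}\label{eq:reg}
|\partial_xh^b_{s,t}|\le V_T,\qquad\partial_x^2h^b_{s,t}\ge-V_T,\qquad\|V_T\|_{L^r(\P)}\le CT^{2N}\quad\text{for all }r<\infty .
\end{equation}
By Theorem~\ref{thm:flow}, $\partial_xh^b_{s,t}$ is nondecreasing in $b$. Together with stationarity this yields
\begin{equation}\label{eq:isometry}
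\E\int_0^1|\partial_xh^a_{s,t}-\partial_xh^b_{s,t}|\dd x=|a-b| .
\end{equation}

For random functions $f_T$ on $\R$, indexed by $T\in\N$, we write $f_T\prec T^\beta$ if
\[
\Big\|\sup_x\jb x^{-\gamma}|f_T(x)|\Big\|_{L^r(\P)}\le C_{\gamma,r}T^{\beta+\gamma}\qquad\text{for all }\gamma>0,\ r<\infty .
\]

\begin{lemma}\label{lem:perturb}
The following bounds hold with the supremum over $-3T\le s\le t\le3T$ included on the left-hand side.
\begin{enumerate}
\item If $\chi_T\prec T^{1/2}$, then $S_{s,t}(\chi_T+\ell_b)-h^b_{s,t}\prec T^{1/2}$. Here $\chi_T$ may depend on $W$, and may range over a family whose supremum in absolute value is $\prec T^{1/2}$.
\item Under the restriction $t-s\le1$, we have $h^b_{s,t}-\ell_b\prec1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z=Z_{\gamma,3T}$ and $Y=\sup_x\jb x^{-\gamma}|\chi_T(x)|$. The payoffs for the two data differ by at most $Y(\bE\jb{X^*})^\gamma$. For a control which is competitive for either datum, \eqref{eq:apriori} bounds this by
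\[
CY(Y+Z+T)^{N\gamma}\jb x^\gamma .
\]
As $\gamma$ is arbitrarily small, the first claim follows.

For the second, \eqref{eq:young} and \eqref{eq:Ibound} bound every payoff above by $bx+CZ^q(\bE\jb{X^*})^{q\gamma}$. They bound the payoff of $\alpha=0$ below by $bx-CZ^q\jb x^{q\gamma}$. We conclude by \eqref{eq:apriori}.
\end{proof}

\begin{prop}\label{prop:flat}
There is a convex function $\bH\colon\R\to\R$, locally bounded uniformly in $\nu$, such that
\[
\sup_{s\in[-T-1,-T],\ t\in[0,1]}\big|h^b_{s,t}-\ell_b-T\bH(b)\big|\prec T^{1/2}.
\]
Conditions 2 and 3 of Assumption~\ref{ass:H}, apart from $\nu\le K$, are not needed here.
\end{prop}

\begin{proof}
\emph{Concentration.} Let $\Lambda_T=\E h^b_{0,T}(0)$. We claim that
\begin{equation}\label{eq:conc}
\|h^b_{0,T}(0)-\Lambda_T\|_{L^r(\P)}\le CT^{1/2+\gamma}\qquad\text{for all }\gamma>0,\ r<\infty .
\end{equation}
For white noise, let $f$ belong to the Cameron--Martin space. By \eqref{eq:Ismooth}, replacing $W$ by $W+f$ changes every payoff by at most
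\[
\int_0^T\|\partial_tf(t)\|_{L^\infty}\dd t\le\sqrt{Q(0)T}\,\|f\|_{\mathrm{CM}} .
\]
A measurable functional which is $\sigma$-Lipschitz in the Cameron--Martin directions deviates from its median by more than $y$ with probability at most $2e^{-y^2/(2\sigma^2)}$ \cite[Chapter 4]{Bog98}. This gives \eqref{eq:conc}.

For kicks, replace one $F_k$ by an independent copy $F_k'$. Every payoff changes by at most $\bE|F_k-F'_k|(X_{T-k})$. By \eqref{eq:apriori}, the resulting change of $h^b_{0,T}(0)$ has $L^r$-norm $O(T^\gamma)$ for all $\gamma$ and $r$. The Doob martingale differences of $h^b_{0,T}(0)$ are conditional expectations of these changes, so Burkholder's inequality gives \eqref{eq:conc}.

Apply \eqref{eq:conc}, with $r$ large, at $T^{2N}$ equally spaced points of $[0,1]$, and use \eqref{eq:reg} between them. Summing over unit intervals, we obtain
\begin{equation}\label{eq:conc2}
h^b_{0,T}-\ell_b-\Lambda_T\prec T^{1/2}.
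\end{equation}

\emph{The mean.} Since $h^b_{0,k+n}=S_{k,k+n}h^b_{0,k}$, Lemma~\ref{lem:perturb} and \eqref{eq:conc2} give
\[
|\Lambda_{k+n}-\Lambda_k-\Lambda_n|\le C(k+n)^{1/2+\gamma}\qquad\text{for }k,n\in\N .
\]
Take $\gamma<\frac12$. The de Bruijn--Erd\H os lemma on almost subadditive sequences \cite{dBE52}, applied to $\pm\Lambda$, shows that $\Lambda_T/T$ has a finite limit $\bH(b)$. Summing the inequality along $k=n=2^jT$ gives $|\Lambda_T-T\bH(b)|\le CT^{1/2+\gamma}$. The case $T=1$ bounds $\bH$. Payoffs are affine in $b$, so $\bH$ is convex.

\emph{Non-integer times.} Write $h^b_{s,t}=S_{-T,t}h^b_{s,-T}$ and $h^b_{-T,t}=S_{0,t}h^b_{-T,0}$, and apply both parts of Lemma~\ref{lem:perturb}.
\end{proof}

The equation has no Galilean symmetry, but the noise does. As in \cite{BD23}, this is enough for a one-sided bound on the curvature.

\begin{prop}\label{prop:convex}
For $b$ in any bounded set there is $c_0>0$, independent of $\nu$, such that
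\[
\bH(b+\delta)+\bH(b-\delta)-2\bH(b)\ge c_0\delta^m\qquad\text{for all }\delta\in[0,1].
\]
\end{prop}

\begin{proof}
Write $\Phi(b,L,W)$ for $h^b_{-T,0}(0)$. For $|\eps|\le1$ let $L_\eps=L(\cdot-\eps)$ and
\[
W^\eps(t,x)=\int_0^tW(\mathrm dr,x-\eps r)=W(t,x-\eps t)+\eps\int_0^t\partial_xW(r,x-\eps r)\dd r .
\]
The field $W^\eps$ has the law of $W$. Indeed, for white noise it is Gaussian with the same covariance, and for kicks each $F_k$ is merely translated. The substitution $\alpha\mapsto\alpha+\eps$ gives
\[
\Phi(b,L_\eps,W)=\Phi(b,L,W^\eps)+\eps bT .
\]
This is clear from \eqref{eq:Ismooth} for smooth $W$, and follows in general by the approximation used for \eqref{eq:approx}. Hence
\begin{equation}\label{eq:shear}
T^{-1}\E\,\Phi(b,L_\eps,W)\to\bH(b)+\eps b\qquad\text{as }T\to\infty .
\end{equation}

Now fix $W$ and omit it from the notation. As a supremum of affine functionals, $\Phi$ is jointly convex in $(b,L)$. It is also nonincreasing in $L$. Let $\eps\in[0,1]$ and $\omega=K\eps^{m'}/2$. By condition 2 of Assumption~\ref{ass:H}, $\frac12(L_\eps+L_{-\eps})\le(1+\omega)L+\omega$. Therefore
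\begin{align*}
\tfrac12\Phi(b-\delta,L_\eps)+\tfrac12\Phi(b+\delta,L_{-\eps})
&\ge\Phi(b,(1+\omega)L)-\omega T\\
&\ge(1+2\omega)\Phi(b,L)-2\omega\,\Phi(b,L/2)-\omega T .
\end{align*}
The second step writes $L$ as a convex combination of $L/2$ and $(1+\omega)L$. Proposition~\ref{prop:flat} also applies to the Lagrangian $L/2$. Taking expectations and using \eqref{eq:shear}, we find
\[
\tfrac12\bH(b-\delta)+\tfrac12\bH(b+\delta)-\eps\delta\ge\bH(b)-C\eps^{m'} .
\]
Since $m'(m-1)=m$, it remains to take for $\eps$ a small multiple of $\delta^{m-1}$.
\end{proof}

\section{Ergodicity}

\subsection{A coupling argument}

The arguments of this subsection are deterministic. Fix $S=S_{s,t}$ with $\tau=t-s\ge C_0^2$, and a point $z\in\R$. We measure the influence of the initial datum to the right and to the left of $z$ by
\begin{align*}
e^+_z[\phi](x)&=\sup\{S\phi(x)-S\tilde\phi(x)\colon\tilde\phi\in\cX,\ \tilde\phi=\phi\text{ on }(-\infty,z]\},\\
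e^-_z[\phi](x)&=\sup\{S\phi(x)-S\tilde\phi(x)\colon\tilde\phi\in\cX,\ \tilde\phi=\phi\text{ on }[z,\infty)\}.
\end{align*}
The first lemma shows that two solutions which depend on opposite sides of $z$ have almost ordered derivatives, whatever their initial data.

\begin{lemma}\label{lem:couple}
Let $\phi,\psi\in\cX$.
\begin{enumerate}
\item There are $\tilde\phi\le\phi$ and $\tilde\psi\le\psi$ in $\cX$ such that $\tilde\phi=\phi$ on $(-\infty,z]$, $\tilde\psi=\psi$ on $[z,\infty)$, and $S\tilde\psi-S\tilde\phi$ is nondecreasing.
\item For $w=S\psi-S\phi$ and $x\le y$,
\[
w(y)-w(x)\ge-e^+_z[\phi](y)-e^-_z[\psi](x).
\]
\item Suppose that $\zeta\in\cX$ satisfies $\zeta\ge\phi$ on $[z,\infty)$ and $S\zeta(x)\le S\phi(x)-A\sqrt\tau$, where $A\ge C_0+1$. Then
\[
e_z^+[\phi](x)\le C\sqrt\tau\,e^{-A}.
\]
The same holds for $e^-_z$, with $(-\infty,z]$ in place of $[z,\infty)$.
\end{enumerate}
\end{lemma}

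\begin{proof}
Let $f=\psi-\phi$, and define
\[
\tilde\phi(x)=\psi(x)-\max_{[z,x]}f\quad\text{for }x\ge z,\qquad
\tilde\psi(x)=\phi(x)+\min_{[x,z]}f\quad\text{for }x\le z,
\]
leaving the functions unchanged elsewhere. The difference $\tilde\psi-\tilde\phi$ equals $\min_{[x,z]}f$ to the left of $z$ and $\max_{[z,x]}f$ to the right. It is nondecreasing, so the first claim follows from \eqref{eq:contraction}.

The second claim follows from the first, because $0\le S\phi-S\tilde\phi\le e^+_z[\phi]$ and $0\le S\psi-S\tilde\psi\le e^-_z[\psi]$.

For the third, let $\tilde\phi\in\cX$ be any function equal to $\phi$ on $(-\infty,z]$. Then $\phi\le\tilde\phi\vee\zeta$, and \eqref{eq:softmax} with $\lambda=\sqrt\tau$ gives
\[
e^{S\tilde\phi(x)/\sqrt\tau}\ge(1-e^{C_0-A})\,e^{S\phi(x)/\sqrt\tau}.
\]
Taking logarithms proves the bound. The argument for $e^-_z$ is the same.
\end{proof}

For solutions of different slopes, the strict convexity of $\bH$ provides a separating point $z$.

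\begin{lemma}\label{lem:separate}
Let $\delta\in(0,1]$ and $a_j=a+j\delta$ for $j=0,1,2,3$. Let $c_0$ be a constant as in Proposition~\ref{prop:convex} for $a_1$ and $a_2$, and put $z=\tau(\bH(a_2)-\bH(a_1))/\delta$. Suppose that $A=\frac12c_0\delta^m\sqrt\tau\ge C_0+1$, and that $\chi\in\cX$ and $x\in\R$ satisfy
\begin{equation}\label{eq:hyp}
|x|\le\tfrac14c_0\delta^{m-1}\tau,\qquad\max_{j}\big|S(\chi+\ell_{a_j})(x)-a_jx-\tau\bH(a_j)\big|\le\tfrac18c_0\delta^m\tau .
\end{equation}
Then
\[
e^+_z[\chi+\ell_{a_0}](x)+e^-_z[\chi+\ell_{a_3}](x)\le C\sqrt\tau\,e^{-A}.
\]
\end{lemma}

\begin{proof}
The function $\zeta=\chi+\ell_{a_1}-\delta z$ dominates $\chi+\ell_{a_0}$ on $[z,\infty)$. By \eqref{eq:hyp} and Proposition~\ref{prop:convex},
\[
S\zeta(x)-S(\chi+\ell_{a_0})(x)\le\delta x-\tau\big(\bH(a_2)+\bH(a_0)-2\bH(a_1)\big)+\tfrac14c_0\delta^m\tau\le-A\sqrt\tau .
\]
Lemma~\ref{lem:couple}(3) bounds the first term. For the second term use $\zeta=\chi+\ell_{a_2}+\delta z$, which dominates $\chi+\ell_{a_3}$ on $(-\infty,z]$, and the second difference of $\bH$ at $a_2$.
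\end{proof}

\subsection{Existence of global solutions}

We first apply the coupling to affine data which are started at different times.

\begin{theorem}\label{thm:rate}
Let Assumptions~\ref{ass:H} and~\ref{ass:W} hold, and let $b\in\R$. There is a random function $u^b\in L^1_{\mathrm{loc}}(\R)$ such that, for every $\gamma>0$ and all $T\in\N$,
\begin{equation}\label{eq:rate}
\E\int_0^1|\partial_xh^b_{-T,0}-u^b|\dd x\le CT^{-\frac1{2m}+\gamma}.
\end{equation}
The constant is independent of $\nu$ and locally uniform in $b$.
\end{theorem}

\begin{proof}
We may assume that $\gamma<\frac1{2m}$ and, by \eqref{eq:reg}, that $T$ is large. Let $T'\in[T,2T]$ be an integer, and put
\[
\delta=T^{-\frac1{2m}+\gamma},\qquad S=S_{-T,0},\qquad\chi=h^b_{-T',-T}-\ell_b-(T'-T)\bH(b).
\]
By Proposition~\ref{prop:flat}, $\chi\prec T^{1/2}$. Since $\delta^mT=T^{1/2+m\gamma}$, Lemma~\ref{lem:perturb} and Proposition~\ref{prop:flat} provide an event $E$, whose probability decays faster than every power of $T$, outside which \eqref{eq:hyp} holds with $a=b$ for all $x\in[0,1]$, both for this $\chi$ and for $\chi=0$.

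Let $w=h^{b+3\delta}_{-T,0}-h^b_{-T',0}$. Up to a constant, $w=S\ell_{b+3\delta}-S(\chi+\ell_b)$. By Lemmas~\ref{lem:separate} and~\ref{lem:couple}(2), outside $E$ we have
\[
w(y)-w(x)\ge-\eps_T\quad\text{for }0\le x\le y\le1,\qquad\eps_T=C\sqrt T\exp(-\tfrac12c_0T^{m\gamma}).
\]
By \eqref{eq:reg}, $w'$ is bounded by $2V_T$ and has total variation at most $8V_T$ on $(0,1)$. Divide $(0,1)$ into $n=T^{2N+1}$ equal intervals, and compare $w'$ with its mean on each of them. Outside $E$ this gives
\[
\int_0^1(w')_-\dd x\le n\eps_T+8V_T/n .
\]
On $E$ we use the bound $2V_T$ and the Cauchy--Schwarz inequality. Altogether, $\E\int_0^1(w')_-\le C/T$.

By stationarity $\E\int_0^1w'=3\delta$, so $\E\int_0^1|w'|\le3\delta+C/T$. By \eqref{eq:isometry}, changing the slope from $b+3\delta$ back to $b$ costs a further $3\delta$. Thus
\[
\E\int_0^1|\partial_xh^b_{-T,0}-\partial_xh^b_{-T',0}|\dd x\le6\delta+C/T .
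\]
Summing over dyadic scales shows that $\partial_xh^b_{-T,0}$ is Cauchy in $L^1(\P\otimes\mathrm dx)$ on $(0,1)$, with the stated rate. By stationarity the same holds on every unit interval.
\end{proof}

For $\phi\in\cX$ we write $[\phi]=\phi-\phi(0)$.

\begin{prop}\label{prop:exist}
Almost surely the following statements hold.
\begin{enumerate}
\item For every rational $c$ there is a global solution $h^c$ of slope $c$.
\item For every real $b$ there are global solutions $h^{b+}$ and $h^{b-}$ of slope $b$ such that, for all $t$, $[h^c(t)]\to[h^{b\pm}(t)]$ locally uniformly as $c\to b\pm$ through the rationals.
\item The set $\Xi$ of those $b$ for which $h^{b+}-h^{b-}$ is not constant is at most countable.
\end{enumerate}
Moreover, $\P(b\in\Xi)=0$ for every $b\in\R$.
\end{prop}

\begin{proof}
Fix $c\in\mathbb Q$ and $n\in\Z$. By Theorem~\ref{thm:rate} and a time shift, $\partial_xh^c_{-T,n}$ converges to a limit $u^c_n$. Let $U^c_n(x)=\int_0^xu_n^c$. The variables
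\[
\int_j^{j+1}|\partial_xh^c_{-T,n}-u^c_n|\dd x,\qquad j\in\Z,
\]
form a stationary sequence with mean $O(T^{-1/(4m)})$. The maximal ergodic inequality therefore gives
\[
\P\big(\|[h^c_{-T,n}]-U^c_n\|>\eta\big)\le C\eta^{-1}T^{-1/(4m)}\qquad\text{for }\eta>0,\ T\ge2|n|+1 .
\]
By the Borel--Cantelli lemma, $[h^c_{-T,n}]\to U^c_n$ in the norm of $\cX$, almost surely along $T=2^k$. Hence $U^c_n\in\cX_c$, and Theorem~\ref{thm:flow} gives
\begin{equation}\label{eq:consistent}
[S_{n,n+1}U^c_n]=U^c_{n+1}.
\end{equation}
Adding suitable constants to the $U^c_n$ and applying the flow between integer times yields $h^c$.

The functions $u^c_n$ are nondecreasing in $c$. Let $u_n^{b\pm}$ be their monotone limits as $c\to b\pm$, and let $U_n^{b\pm}$ be the primitives vanishing at the origin. By monotonicity, $U^c_n\to U^{b\pm}_n$ boundedly. For rational $c<b<c'$, the functions $U^{b\pm}_n$ lie between $U^c_n$ and $U^{c'}_n$, so they have slope $b$. By the continuity in Theorem~\ref{thm:flow}, \eqref{eq:consistent} passes to the limit and the convergence extends to all real times. This proves the second statement.

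If $b\in\Xi$, then $b$ is a jump point of one of the countably many monotone functions $c\mapsto\int_j^{j+1}u^c_n$, with $j,n\in\Z$. This proves the third statement. Each of these functions has expectation $c$, so it almost surely has no jump at a given $b$.
\end{proof}

\subsection{Uniqueness and attraction}

By Proposition~\ref{prop:flat}, integer time shifts and the Borel--Cantelli lemma, there is an event $\Omega_0$ of probability one on which Proposition~\ref{prop:exist} holds and
\begin{equation}\label{eq:shape}
\sup_{|x|\le\tau}\big|h^c_{t-\tau,t}(x)-cx-\tau\bH(c)\big|=o(\tau)\qquad\text{as }\tau\to\infty,
\end{equation}
for all $c\in\mathbb Q$ and all $t\in\R$. We work on $\Omega_0$ throughout this subsection.

Call a sequence of functions $w_n$ \emph{asymptotically nondecreasing} if, for every $R>0$,
\[
\liminf_{n\to\infty}\ \inf_{-R\le x\le y\le R}\big(w_n(y)-w_n(x)\big)\ge0 .
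\]
The next proposition restricts only the final profile. In particular, it requires no bound on a global solution in the distant past.

\begin{prop}\label{prop:trap}
Let $b,t\in\R$, $\tau_n\to\infty$, $\phi_n\in\cX$ and $g_n=S_{t-\tau_n,t}\phi_n$. Suppose that
\begin{equation}\label{eq:macro}
\sup_{|x|\le\tau_n}|g_n(x)-g_n(0)-bx|=o(\tau_n).
\end{equation}
Then $h^{b+}(t)-g_n$ and $g_n-h^{b-}(t)$ are asymptotically nondecreasing. In particular, if $b\notin\Xi$, then $[g_n]\to[h^{b+}(t)]$ locally uniformly.
\end{prop}

\begin{proof}
Write $\tau=\tau_n$ and $S=S_{t-\tau,t}$.

\emph{Comparison with affine data.} We claim that $S\ell_c-g_n$ is asymptotically nondecreasing for every rational $c>b$. Choose a rational $a\in(b,c)$ with $\delta=(c-a)/3\le1$. Let $z$ and $c_0$ be as in Lemma~\ref{lem:separate}, and let $\eta=\min(1,c_0\delta^{m-1}/4)$. That lemma with $\chi=0$, together with \eqref{eq:shape}, gives
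\begin{equation}\label{eq:leaks}
\sup_{|x|\le\eta\tau}\big(e^+_z[\ell_a](x)+e^-_z[\ell_c](x)\big)\to0 .
\end{equation}

Apply Lemma~\ref{lem:couple}(1) to the pair $(\ell_a,\phi_n)$, and call the resulting functions $\tilde\ell$ and $\zeta$. Thus $\zeta\le\phi_n$, with equality on $[z,\infty)$, and $S\zeta-S\tilde\ell$ is nondecreasing. By \eqref{eq:leaks}, $S\tilde\ell=S\ell_a+o(1)$ on $[-\eta\tau,\eta\tau]$. Uniformly for $|y|\le R$, \eqref{eq:shape} and \eqref{eq:macro} now give
\begin{align*}
S\zeta(y)&\le S\zeta(\eta\tau)-\big(S\tilde\ell(\eta\tau)-S\tilde\ell(y)\big)\\
&\le g_n(\eta\tau)-a\eta\tau+o(\tau)\\
&=S\phi_n(y)-(a-b)\eta\tau+o(\tau).
\end{align*}
Lemma~\ref{lem:couple}(3) applies with $A$ of order $\sqrt\tau$, so $e^+_z[\phi_n]\to0$ uniformly on $[-R,R]$. The claim follows from \eqref{eq:leaks} and Lemma~\ref{lem:couple}(2), applied to the pair $(\phi_n,\ell_c)$.

Exchanging left and right shows that $g_n-S\ell_c$ is asymptotically nondecreasing for every rational $c<b$.

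\emph{Comparison with global solutions.} Let $b<c<c'$, with $c$ and $c'$ rational. The constant sequence $h^{c'}(t)=Sh^{c'}(t-\tau)$ satisfies \eqref{eq:macro} with slope $c'$. By the first step, $h^{c'}(t)-S\ell_c$ is asymptotically nondecreasing. Adding $S\ell_c-g_n$, we see that $h^{c'}(t)-g_n$ is asymptotically nondecreasing. Letting $c'\downarrow b$ proves the assertion for $h^{b+}$, and the assertion for $h^{b-}$ is symmetric. If $b\notin\Xi$, the two resulting bounds on the increments of $g_n$ coincide.
\end{proof}

It remains to check \eqref{eq:macro} for a fixed initial datum.

\begin{lemma}\label{lem:shape}
For every $b,t\in\R$ and $\phi\in\cX_b$,
\[
\sup_{|x|\le\tau}\big|S_{t-\tau,t}\phi(x)-bx-\tau\bH(b)\big|=o(\tau)\qquad\text{as }\tau\to\infty .
\]
\end{lemma}

\begin{proof}
Write $S=S_{t-\tau,t}$. For rational $c<b<c'$, the function $\phi-(\ell_c\vee\ell_{c'})$ is bounded above. The upper bound follows from \eqref{eq:max}, \eqref{eq:shape} and the continuity of $\bH$, on letting $c,c'\to b$.

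For the lower bound, fix $D\ge2+|\bH(c\pm1)-\bH(c)|$ for all $c$ with $|c-b|\le1$, and let such a $c$ be rational. Considering $|x|\le D\tau$ and $|x|>D\tau$ separately, we find that on all of $\R$
\[
\ell_c\le\big(\phi+|b-c|D\tau+o(\tau)\big)\vee(\ell_{c+1}-D\tau)\vee(\ell_{c-1}-D\tau).
\]
Apply $S$ and use \eqref{eq:max} twice. By \eqref{eq:shape}, $S\ell_{c\pm1}-D\tau\le S\ell_c-\tau+o(\tau)$ on $[-\tau,\tau]$. For large $\tau$ the maximum must therefore be attained by the first entry, so
\[
S\ell_c\le S\phi+|b-c|D\tau+o(\tau)\qquad\text{on }[-\tau,\tau].
\]
Use \eqref{eq:shape} once more and let $c\to b$.
\end{proof}

We can now prove the one force, one solution principle.

\begin{theorem}\label{thm:main}
Let Assumptions~\ref{ass:H} and~\ref{ass:W} hold. There is a random, at most countable set $\Xi\subset\R$, with $\P(b\in\Xi)=0$ for every $b$, such that the following holds on a single event of probability one.
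\begin{enumerate}
\item For every $b\in\R$, equation \eqref{eq:HJ} has a global solution $h^b$ of slope $b$.
\item If $b\notin\Xi$, every global solution of slope $b$ differs from $h^b$ by a constant.
\item If $b\notin\Xi$, then for all $t\in\R$ and all $\phi\in\cX_b$,
\[
[S_{s,t}\phi]\to[h^b(t)]\qquad\text{locally uniformly as }s\to-\infty .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\Xi$ and $h^b=h^{b+}$ from Proposition~\ref{prop:exist}, and let $b\notin\Xi$. If $h$ is a global solution of slope $b$, then $g_n=h(t)=S_{t-n,t}h(t-n)$ satisfies \eqref{eq:macro}. By Proposition~\ref{prop:trap}, $[h(t)]=[h^b(t)]$ for all $t$. Since the flow commutes with constants, $h-h^b$ is also independent of $t$. The last assertion follows from Lemma~\ref{lem:shape} and Proposition~\ref{prop:trap}.
\end{proof}

\subsection{Invariant measures and the inviscid limit}

Let time range over $\R$ for white noise and over $\Z$ for kicks. Then $[S_{0,t}\phi]$ is a time-homogeneous Markov process on $\{\phi\in\cX\colon\phi(0)=0\}$, which we equip with the topology of locally uniform convergence. Let $\mu_b$ be the law of $[h^b(0)]$. By Theorems~\ref{thm:rate} and~\ref{thm:main}, $\partial_xh^b(0)=u^b$ almost surely.

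\begin{cor}\label{cor:inv}
The measure $\mu_b$ is invariant, and the law of $[S_{0,t}\phi]$ converges weakly to $\mu_b$ for every $\phi\in\cX_b$. Every invariant probability measure carried by $\bigcup_b\cX_b$ is a mixture of the $\mu_b$, and $\mu_b$ is the only one carried by $\cX_b$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}(3), $[h^b(t)]$ is almost surely a function of the increments of $W$ up to time $t$, and its law does not depend on $t$. Thus $\mu_b$ is invariant. The variable $[S_{0,t}\phi]$ has the law of $[S_{-t,0}\phi]$, which proves the convergence.

Let $\mu$ be invariant and carried by $\bigcup_b\cX_b$, and let $b(\phi)$ denote the slope of $\phi$. Letting $t\to\infty$ in the invariance identity gives $\mu=\int\mu_{b(\phi)}\,\mu(\mathrm d\phi)$ by dominated convergence.
\end{proof}

By Birkhoff's theorem, the corollary classifies in particular all spatially homogeneous invariant measures of \eqref{eq:CL} with a finite first moment.

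\begin{cor}\label{cor:nu}
Suppose that $H$ satisfies the inequality in condition 3 of Assumption~\ref{ass:H}, and write $u^{b,\nu}$ for $u^b$. Then
\[
\lim_{\nu\to0}\E\int_0^1|u^{b,\nu}-u^{b,0}|\dd x=0 .
\]
\end{cor}

\begin{proof}
Fix $T$. The function $h^b_{-T,0}$ converges locally uniformly to its inviscid counterpart as $\nu\to0$. Indeed, this holds for smooth forcing, and \eqref{eq:approx} is uniform in $\nu$. By \eqref{eq:reg} the derivatives are bounded in $BV(0,1)$, so they converge in $L^1(0,1)$. By dominated convergence they also converge in mean. Since \eqref{eq:rate} is uniform in $\nu$, letting $T\to\infty$ proves the claim.
\end{proof}

\end{document}
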